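\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newcommand{\av}[2]{\langle #1\rangle_{#2}}
\newcommand{\Ob}{\overline{\Omega}}
\newcommand{\R}{\mathbb{R}}
\DeclareMathOperator*{\osc}{osc}
\DeclareMathOperator{\dv}{div}

\begin{document}
\title[Full cross-diffusion limit in the nonstationary SKT model]
{Full cross-diffusion limit in the nonstationary
Shigesada-Kawasaki-Teramoto model}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the time-dependent Shigesada-Kawasaki-Teramoto competition
model when its two cross-diffusion coefficients are large and
comparable. Kan-on observed formally that the model has a limiting
system in this regime, and Kuto justified the limit for steady states.
We justify it for the evolution problem, in every space dimension and
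with no restriction on the size of the initial data or on the other
coefficients. The main step is an $L^{\infty}$ bound at positive times
which depends neither on the cross-diffusion coefficients nor on the
initial data. We deduce that the product of the two densities becomes
spatially constant, uniformly in time and at an algebraic rate, and
that solutions converge locally uniformly to classical solutions of a
nonlocal scalar parabolic equation. We identify the initial values of
the limit and show that it is never completely segregated while both
species are present.
\end{abstract}

\maketitle

\section{Introduction}
We consider the quasilinear parabolic problem
\begin{equation}\label{SKT}
\begin{cases}
u_{t}=\Delta[\,(d_{1}+\alpha v)u\,]+f(u,v)
&\mbox{in}\ \Omega\times(0,\infty),\\
v_{t}=\Delta[\,(d_{2}+\beta u)v\,]+g(u,v)
&\mbox{in}\ \Omega\times(0,\infty),\\
\partial_{\nu}u=\partial_{\nu}v=0
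&\mbox{on}\ \partial\Omega\times(0,\infty),\\
u(\cdot,0)=u_{0},\quad v(\cdot,0)=v_{0}&\mbox{in}\ \Omega,
\end{cases}
\end{equation}
with the Lotka-Volterra terms
\[
f(u,v):=u(a_{1}-b_{1}u-c_{1}v),\qquad
g(u,v):=v(a_{2}-b_{2}u-c_{2}v).
\]
The habitat $\Omega\subset\R^{N}$ $(N\ge1)$ is a smooth bounded domain
with outer unit normal $\nu$, and all coefficients are positive
constants. The unknowns are the densities of two competing species.
Each species moves at random, at a rate which increases with the
density of its competitor. Shigesada, Kawasaki and Teramoto \cite{SKT}
introduced this mechanism, called {\it cross-diffusion}, to explain
spatial segregation, and \eqref{SKT} is known as the SKT model.

We always assume that $u_{0},v_{0}\in C^{1}(\Ob)$ are nonnegative and
that neither vanishes identically. By Amann's theory \cite{Am1,Am2}
(see also \cite{LNW}), for $p>N$, $p\ge2$, problem \eqref{SKT} has a
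unique maximal solution in $C([0,T_{\max});W^{1,p}(\Omega)^{2})$. It
is smooth and positive on $\Ob\times(0,T_{\max})$, and its $W^{1,p}$
norm is unbounded if $T_{\max}<\infty$.

Much of what is known about the patterns produced by \eqref{SKT} comes
from limiting systems for large cross-diffusion. Lou and Ni
\cite{LN1,LN2} initiated this approach for steady states, letting
$\alpha\to\infty$ with $\beta$ fixed. The {\it full cross-diffusion
limit} is the regime $\alpha,\beta\to\infty$,
$\alpha/\beta\to\gamma>0$. Here Kan-on \cite{Ka} observed formally
that a limiting system exists for the nonstationary problem too.
Indeed, the large terms should force $uv$ to be independent of $x$,
and they cancel both in the equation for $u-(\alpha/\beta)v$ and in
the equation for $\int_{\Omega}u$. This suggests the system
\begin{equation}\label{L}
\begin{cases}
(u-\gamma v)_{t}=\Delta(d_{1}u-\gamma d_{2}v)+f(u,v)-\gamma g(u,v)
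&\mbox{in}\ \Omega,\\
uv=\tau(t),\quad u\ge0,\quad v\ge0&\mbox{in}\ \Omega,\\
\partial_{\nu}u=\partial_{\nu}v=0&\mbox{on}\ \partial\Omega,\\
\dfrac{d}{dt}\displaystyle\int_{\Omega}u=\int_{\Omega}f(u,v).
\end{cases}
\end{equation}
It is a scalar parabolic equation for $u-\gamma v$, coupled with a
nonlocal condition which determines $\tau(t)$. Kuto proved that
\eqref{L} describes the steady states.

\begin{thm}[\cite{Ku1,Ku2}]\label{Kthm}
Let $\eta\in(0,1)$. The steady states of \eqref{SKT} with
$\eta\le\alpha/\beta\le1/\eta$ are bounded independently of $\alpha$
and $\beta$. If $a_{1}/a_{2}$ differs from $b_{1}/b_{2}$ and
$c_{1}/c_{2}$, then in the full cross-diffusion limit every sequence
of positive nonconstant steady states has a subsequence converging in
$C^{1}(\Ob)$ to a steady state of \eqref{L} with $\tau>0$.
\end{thm}

The steady states of \eqref{L} are studied in \cite{Ku1,Ku2}, and the
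stationary Dirichlet problem in \cite{IKS}. Whether \eqref{L} also
describes the dynamics has, to our knowledge, remained open. The
obstacle is the lack of pointwise estimates for \eqref{SKT}. Global
weak solutions were constructed by Chen and J\"ungel \cite{CJ}. Bounded
classical solutions were obtained by Kim \cite{Ki} and by Lou and
Winkler \cite{LW} when $d_{1}=d_{2}$ and $N\le3$ (with $\Omega$
convex), and by Desvillettes and Moussa \cite{DM} for small data
without reaction. For the triangular case $\beta=0$ see
\cite{LNW,BDD}. These results do not give bounds which survive as
$\alpha,\beta\to\infty$.

Our aim is to extend both parts of Theorem \ref{Kthm} to all solutions
of the evolution problem. We begin with the a priori estimate, under
the condition
\begin{equation}\label{cond}
\beta\ge\eta,\qquad \eta\le\alpha/\beta\le1/\eta.
\end{equation}

\begin{thm}\label{Linfthm}
For each $\eta\in(0,1)$ there is a constant
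$C=C(\eta,\Omega,d_{i},a_{i},b_{i},c_{i})$ with the following
property. If \eqref{cond} holds, then every solution of \eqref{SKT}
has $T_{\max}=\infty$ and satisfies
\begin{equation}\label{univ}
\|u(\cdot,t)\|_{\infty}+\|v(\cdot,t)\|_{\infty}\le C(1+t^{-2})
\qquad\mbox{for all}\ t>0.
\end{equation}
\end{thm}

The point of the theorem is that $C$ is independent of $\alpha$,
$\beta$ and $(u_{0},v_{0})$. The stationary bound in \cite{Ku1} comes
from evaluating suitable combinations of the equations at the maximum
points of $u$ and $v$. For \eqref{SKT} these combinations contain both
$u_{t}$ and $v_{t}$, and no sign is available.

We use instead the two time scales of the system. Suppose that
$\alpha=\beta=k$ and that the solution has size $M$, and put
$\kappa=kM$. On a ball of radius $r$, the difference $u-v$ changes in
time $r^{2}$, whereas $uv$ relaxes in time $r^{2}/\kappa$. We compare
the slow motion with a uniformly parabolic scalar equation, and the
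fast motion with the porous medium equation. This shows that the mean
oscillation of $(u,v)/M$ is at most a negative power of $\kappa$ at
{\it every} small scale. Such a bound still allows the local averages
to drift over infinitely many scales. However, once the averages leave
a small neighbourhood of the origin, the system can be linearized
uniformly in $\kappa$, and the drift stops. The outcome is a H\"older
estimate up to an error $\kappa^{-\sigma}$ (Proposition \ref{key}),
which rules out concentration.

This estimate also gives the full cross-diffusion limit.

\begin{thm}\label{limthm}
\begin{enumerate}[{\rm (i)}]
\item
There is $\sigma>0$ such that, for each $t_{1}>0$, all solutions of
\eqref{SKT} with \eqref{cond} satisfy
\[
\max_{\Ob}(uv)(\cdot,t)-\min_{\Ob}(uv)(\cdot,t)\le C\beta^{-\sigma}
\qquad\mbox{for all}\ t\ge t_{1}.
\]
Here $\sigma$ depends only on $\eta,\Omega,d_{i},a_{i},b_{i},c_{i}$,
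and $C$ depends only on these and on $t_{1}$.
\item
Let $(u_{n},v_{n})$ be solutions of \eqref{SKT} with arbitrary initial
data and with $\alpha_{n},\beta_{n}\to\infty$,
$\alpha_{n}/\beta_{n}\to\gamma>0$. Then a subsequence converges,
uniformly on compact subsets of $\Ob\times(0,\infty)$, to a classical
solution $(u,v)$ of \eqref{L}. Either $\tau(t)>0$ for all $t>0$, or
one of $u$ and $v$ vanishes identically.
\item
Let $\mathcal{A}_{\gamma}\subset C(\Ob)^{2}$ be the set of values at
$t=0$ of the bounded classical solutions of \eqref{L} on
$\Ob\times\R$. In the situation of {\rm (ii)}, the distance from
$(u_{n},v_{n})(\cdot,t_{n})$ to $\mathcal{A}_{\gamma}$ tends to zero
for every sequence $t_{n}\to\infty$.
\end{enumerate}
\end{thm}

When the initial data are fixed, the limit can be identified.

\begin{thm}\label{ivpthm}
In Theorem \ref{limthm}{\rm (ii)}, suppose that all $(u_{n},v_{n})$
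have the same initial data $(u_{0},v_{0})$. Then every limit $(u,v)$
is a bounded positive classical solution of \eqref{L} on
$\Ob\times(0,\infty)$, and
\begin{equation}\label{IC}
(u-\gamma v)(\cdot,t)\to u_{0}-\gamma v_{0}\ \mbox{in}\ L^{2}(\Omega),
\qquad\int_{\Omega}u(\cdot,t)\to\int_{\Omega}u_{0}
\qquad\mbox{as}\ t\downarrow0.
\end{equation}
If $u_{0}v_{0}\not\equiv0$, then \eqref{L}, \eqref{IC} has exactly one
such solution, and the whole sequence converges to it.
\end{thm}

In ecological terms, strong mutual avoidance rearranges the two
populations instantly, keeping $u-\gamma v$ and both total populations
unchanged. From then on each density is inversely proportional to the
other. The segregation is always incomplete: even species which start
in disjoint territories coexist at every point for $t>0$. This extends
the exclusion of completely segregated steady states in \cite{Ku2}. We
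do not claim that $t^{-2}$ or $\sigma$ is optimal, and we leave open
the uniqueness of the limit when $u_{0}v_{0}\equiv0$.

Several tools are borrowed. The logarithmic entropy is that of
\cite{CJ}. The duality estimate goes back to Pierre and Schmitt
\cite{PS}, and we use it in the form of \cite{BMM}. Time translates
are estimated as in Alt and Luckhaus \cite{AL}. Integration of the
equations in time is used for the triangular model in \cite{BDD}, and
maximal regularity around a constant state in \cite{DM}. The relevance
of small mean oscillation to cross-diffusion systems was stressed by
Le \cite{Le}.

Section 2 is devoted to \eqref{univ}. Theorem \ref{limthm} is proved
in Section 3 and Theorem \ref{ivpthm} in Section 4. The Appendix
contains the auxiliary fact that a bounded solution can be continued.

We write $U=(u,v)$, $\|\cdot\|_{p}$ for the norm of $L^{p}(\Omega)$,
and $\av{h}{E}$ for the mean value of $h$ over $E$. For $x_{0}\in\Ob$
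we put
\[
\Omega_{r}=\Omega\cap B_{r}(x_{0}),\qquad
Q_{r}=Q_{r}(x_{0},t_{1})=\Omega_{r}\times(t_{1}-r^{2},t_{1}].
\]
Unless stated otherwise, the positive constants $C$ and $c$ depend
only on $\eta$, $\Omega$, $d_{i}$, $a_{i}$, $b_{i}$, $c_{i}$.

\section{Uniform boundedness of solutions}
Replacing $v$ by $(\alpha/\beta)v$ and $c_{i}$ by
$(\beta/\alpha)c_{i}$, we may assume from now on that
\[
\alpha=\beta=:k\ge\eta.
\]
The new $c_{i}$ stay in a compact subset of $(0,\infty)$. Since
$f+g\le C(u+v)-c(u+v)^{2}$, integration of the equations gives
\begin{equation}\label{mass}
\int_{\Omega}(u+v)(\cdot,t)\le C(1+t^{-1}).
\end{equation}
We set
\[
w=u-v,\qquad s=u+v,\qquad z=uv,\qquad y=\sqrt{uv},\qquad
\ell(\xi)=\xi\log\xi-\xi.
\]
From $s=\sqrt{w^{2}+4y^{2}}$ we obtain
$|\nabla U|\le C(|\nabla w|+|\nabla y|)$ and
\begin{equation}\label{weq}
w_{t}=\Delta(d_{1}u-d_{2}v)+f-g
=\dv(\lambda\nabla w+\mu\nabla y)+f-g,
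\end{equation}
where $\lambda=(d_{1}u+d_{2}v)/s$ lies between $d_{1}$ and $d_{2}$,
and $\mu=2(d_{1}-d_{2})y/s$ satisfies $|\mu|\le|d_{1}-d_{2}|$.
Multiplying the equations by $\log u$ and $\log v$, we also obtain
\begin{equation}\label{ent}
(\ell(u)+\ell(v))_{t}+4k|\nabla y|^{2}
\le\Delta[\,d_{1}\ell(u)+d_{2}\ell(v)+k\ell(z)\,]+f\log u+g\log v.
\end{equation}
The central estimate of the paper is the following.

\begin{prop}\label{key}
There are $M_{0}\ge1$, $C>0$ and $\sigma\in(0,1)$ with the following
property. Let $M\ge M_{0}$ and $2M^{-1/2}\le t_{0}<T_{\max}$. If
$u,v\le M$ on $\Ob\times[t_{0}-M^{-1/2},t_{0}]$, then
\[
|U(x,t_{0})-U(x',t_{0})|\le CM\{\,|x-x'|^{\sigma}+(kM)^{-\sigma}\}
\qquad\mbox{for all}\ x,x'\in\Ob.
\]
\end{prop}

We first collect the facts on scalar equations that will be needed.
Each equation is understood with the homogeneous Neumann condition on
the part of the boundary that lies on $\partial\Omega$.

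\begin{lem}[\cite{GT,LSU,PV,La}]\label{std}
There are $r_{0},\theta\in(0,1)$ such that the following hold for
$x_{0}\in\Ob$, $r\le r_{0}$ and $\rho\le1/2$.
\begin{enumerate}[{\rm (i)}]
\item
There is a smooth $\zeta$ with $0\le\zeta\le1$, $\zeta=1$ on
$\Omega_{r}$, $\zeta=0$ outside $B_{2r}(x_{0})$,
$\partial_{\nu}\zeta=0$ and $r|\nabla\zeta|+r^{2}|D^{2}\zeta|\le C$.
\item
If $Y\ge0$ and $-\Delta Y\le b$ weakly in $\Omega_{2r}$, then
\[
\sup_{\Omega_{r}}Y\le C\av{Y}{\Omega_{2r}}
+Cr^{2}\av{|b|^{N+1}}{\Omega_{2r}}^{1/(N+1)}.
\]
If $|Y|+r^{2}|\Delta Y|\le1$ in $\Omega_{2r}$, then
$|Y(x)-Y(x_{0})|\le C|x-x_{0}|/r$ in $\Omega_{r}$.
\item
If $h_{t}=\dv(\lambda\nabla h)$ in $Q_{r}$ with a measurable $\lambda$
between $d_{1}$ and $d_{2}$, then
$\osc_{Q_{\rho r}}h\le C\rho^{\theta}\av{h^{2}}{Q_{r}}^{1/2}$. For the
heat equation this holds with exponent $1$. If $0\le h\le2$ and
$h_{t}=\frac12\Delta h^{2}$ in $Q_{r}$, then
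$\osc_{Q_{\rho r}}h\le C\rho^{\theta}$.
\item
Let $1<p<\infty$ and $\Lambda>0$. The solution of
$h_{t}=\Lambda\Delta(h+G)+F$ in $\Omega\times I$ with zero initial
value satisfies
$\|h\|_{L^{p}}\le C_{p}\|G\|_{L^{p}}+|I|\,\|F\|_{L^{p}}$, where $C_{p}$
is independent of $\Lambda$ and of the interval $I$.
\end{enumerate}
\end{lem}

Near $\partial\Omega$, the function in (i) is obtained by taking it
even in the normal variable of Fermi coordinates. The H\"older
estimates in (iii) reduce to interior ones by flattening and even
reflection. Part (iv) is maximal regularity for the Neumann Laplacian
after a change of the time scale.

Until Proposition \ref{key} is proved, we assume its hypotheses and
replace $U$ by $U/M$. We put
\[
\kappa=kM\ge\eta M,\qquad J=[t_{0}-M^{-1/2},t_{0}],\qquad
J'=[t_{0}-\tfrac12M^{-1/2},t_{0}].
\]
On $\Ob\times J$ we then have $0<u,v\le1$,
$\int_{\Omega}s\le CM^{-1/2}$ and
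\begin{equation}\label{norm}
u_{t}=\Delta(d_{1}u+\kappa z)+f,\qquad
v_{t}=\Delta(d_{2}v+\kappa z)+g,
\end{equation}
where now $f=u(a_{1}-Mb_{1}u-Mc_{1}v)$ and
$g=v(a_{2}-Mb_{2}u-Mc_{2}v)$. In particular $|f|+|g|\le CM\le C\kappa$.
Formulas \eqref{weq} and \eqref{ent} hold with $\kappa$ in place of
$k$. We shall enlarge $M_{0}$ finitely many times, which makes $\kappa$
large as well. All cylinders used below have duration at most
$CM^{-3/4}$, and so they stay inside $\Omega\times J$.

\begin{lem}\label{enlem}
Let $R\le r_{0}/2$, let $I\subset J$ be an interval with
$|I|\le R^{2}$, and let $\tau:I\to[0,1]$ be measurable. Then
\begin{equation}\label{E1}
\int_{I}\int_{\Omega_{R}}|\nabla y|^{2}\le
\frac{CR^{N}}{\kappa}(1+M|I|)
+\frac{C}{R^{2}}\int_{I}\int_{\Omega_{2R}}|z-\tau(t)|^{1/2}.
\end{equation}
If moreover $R\le4M^{-1/2}$, then
$\int_{I}\int_{\Omega_{R}}|\nabla w|^{2}\le CR^{N}$.
\end{lem}

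\begin{proof}
Multiply \eqref{ent} by the function $\zeta$ of Lemma \ref{std}(i) and
integrate. As $\int_{\Omega}\Delta\zeta=0$, we may replace $\ell(z)$
by $\ell(z)-\ell(\tau(t))$, which is at most $C|z-\tau(t)|^{1/2}$ in
absolute value. This gives \eqref{E1}. For the last assertion,
multiply \eqref{weq} by $\zeta^{2}w$ and use \eqref{E1} on
$\Omega_{2R}$ with $\tau=0$.
\end{proof}

The reaction terms are strong at scales above $M^{-1/2}$. There we use
their sign to show that $w$ is small.

\begin{lem}\label{biglem}
There is $\epsilon=\epsilon(N)\in(0,1/8)$ such that
\[
\av{|w(\cdot,t_{1})|}{\Omega_{r}}\le CM^{-\epsilon}
\]
whenever $M^{-1/2-\epsilon}\le r\le r_{0}$ and
$t_{0}-\frac34M^{-1/2}\le t_{1}\le t_{0}$.
\end{lem}

\begin{proof}
Put $p=2N+2$ and $\epsilon=1/(4p(p+1))$. Let $I=[t',t'']\subset J$ with
$|I|\ge1/M$, and let $Y=\int_{I}(d_{1}u+\kappa z)\,dt$. By
\eqref{norm},
\[
-\Delta Y\le u(\cdot,t')+a_{1}\int_{I}u\,dt.
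\]
The right-hand side has $L^{N+1}$ norm at most $CM^{-1/p}$, and
$\|Y\|_{1}\le C\kappa|I|M^{-1/2}$. Since $\kappa|I|\ge\eta$, Lemma
\ref{std}(ii) with $r=r_{0}$ yields
\begin{equation}\label{zsmall}
\frac{1}{|I|}\int_{I}z(x,t)\,dt\le CM^{-1/p}
\qquad\mbox{for all}\ x\in\Ob.
\end{equation}
Let $R=M^{-1/2+\epsilon}$. From \eqref{zsmall} and \eqref{E1} with
$\tau=0$ we get
\[
\int_{Q_{2R}}(|\nabla y|^{2}+1+Mz)
\le CR^{N}(M^{2\epsilon-1}+M^{-1/(2p)}+M^{2\epsilon-1/p})
\le CR^{N}M^{-2\epsilon p}.
\]
Where $w>0$ we have $u^{2}\ge w^{2}$ and $v^{2}\le z$, and
symmetrically where $w<0$. Hence
\[
(f-g)\,\mathrm{sign}\,w\le-cMw^{2}+C(1+Mz).
\]
Take a cutoff $\chi$ for $Q_{2R}$ with $\chi=1$ on $Q_{R}$ and
$|\nabla\chi|^{2}+|\chi_{t}|\le CR^{-2}$. Multiplying \eqref{weq} by
$w^{p-1}\chi^{2p+2}$, we find
\[
\frac1p\int_{\Omega_{R}}w(\cdot,t_{1})^{p}\le\int_{Q_{2R}}
\bigl\{CR^{-2}w^{p}\chi^{2p}-cM|w|^{p+1}\chi^{2p+2}
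+C(|\nabla y|^{2}+1+Mz)\bigr\}.
\]
By Young's inequality, the first two terms in the braces add up to at
most $CR^{-2}(MR^{2})^{-p}=CR^{-2}M^{-2\epsilon p}$. The right-hand
side is therefore at most $CR^{N}M^{-2\epsilon p}$. For
$r=M^{-1/2-\epsilon}$ this gives
$\av{w(\cdot,t_{1})^{p}}{\Omega_{r}}\le CM^{2\epsilon(N-p)}\le
CM^{-\epsilon p}$. Larger $r$ are handled by covering.
\end{proof}

At smaller scales $z$ need not be small, but it is almost independent
of $x$. The proof of this fact uses no information on the continuity
of $w$.

\begin{lem}\label{flatlem}
Let $t_{1}\in J'$, $R\le M^{-1/2}$ and
$\kappa^{-1/(N+3)}\le\rho\le1/2$. Then
\[
\int_{Q_{\rho R}}|\nabla y|^{2}\le C\rho^{1/4}(\rho R)^{N}.
\]
\end{lem}

\begin{proof}
By a translation and a parabolic dilation we may assume that $R=1$,
$t_{1}=0$ and $|f|+|g|\le C$. Put $I=(-\rho^{2},0]$ and
$h_{0}=\rho/\kappa\le\rho^{2}$. By Lemma \ref{enlem},
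\begin{equation}\label{loc}
\int_{-2\rho^{2}}^{0}\int_{\Omega_{4}}|\nabla y|^{2}\le C\rho^{2},
\qquad
\int_{-2\rho^{2}}^{0}\int_{\Omega_{4}}|\nabla w|^{2}\le C.
\end{equation}
Fix $h\in(0,h_{0}]$. For a function $\varphi$ write
$\delta\varphi=\varphi(t)-\varphi(t-h)$ and
$\bar\varphi=(\varphi(t)+\varphi(t-h))/2$, so that
\begin{equation}\label{dz}
\delta z=\bar s\,\delta u-\bar u\,\delta w.
\end{equation}
Let $\zeta$ be the function of Lemma \ref{std}(i) with $r=2$.

{\it Step 1: time translates on $\Omega_{2}$.}
Integrate \eqref{weq} over $(t-h,t)$ and multiply by
$\zeta^{2}\delta w$. Similarly, integrate the equation for $u$ and
multiply by $\zeta^{2}\delta z$. By \eqref{loc}, the $L^{2}$ norms of
$\nabla(\zeta^{2}\delta z)$ and $\nabla(d_{1}u+\kappa z)$ on the
relevant sets are at most $C\rho$ and $C\kappa\rho$. Thus
\begin{equation}\label{dw}
\int_{I}\int_{\Omega}\zeta^{2}(\delta w)^{2}\le Ch\le\frac{C}{\kappa},
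\qquad
\int_{I}\int_{\Omega}\zeta^{2}\delta u\,\delta z
\le Ch\kappa\rho^{2}\le C\rho^{3}.
\end{equation}
Since $\bar u\le\bar s\le2$, \eqref{dz} implies
$\delta u\,\delta z\ge\frac14(\delta z)^{2}-(\delta w)^{2}$. As
$1/\kappa\le\rho^{3}$, it follows that
\begin{equation}\label{dz2}
\av{|\delta z|}{\Omega_{2}\times I}\le C\rho^{1/2}.
\end{equation}

{\it Step 2: passage to $\Omega_{2\rho}$ without loss.}
By \eqref{dz},
\[
(\delta u)_{t}=\Delta(a\,\delta u+e)+\delta f,\qquad
a:=d_{1}+\kappa\bar s,\quad e:=-\kappa\bar u\,\delta w.
\]
Let $\psi_{1}$ solve $(\psi_{1})_{t}=\Delta(a\psi_{1}+\zeta e)$ in
$\Omega\times I$ with the Neumann condition and zero initial value.
Then $\psi_{1}=\Delta\Theta$ with
$\Theta=\int_{-\rho^{2}}^{t}(a\psi_{1}+\zeta e)$, and
\[
\int_{I}\int_{\Omega}\psi_{1}(a\psi_{1}+\zeta e)
=-\frac12\int_{\Omega}|\nabla\Theta(\cdot,0)|^{2}\le0.
\]
Together with $e^{2}/a\le\kappa(\delta w)^{2}$ and \eqref{dw}, this
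gives $\int_{I}\int_{\Omega}a\psi_{1}^{2}\le C$. Put
$\psi_{2}=\delta u-\psi_{1}$. Then
\[
\kappa\,\delta z=a\psi_{2}+E,\qquad E:=a\psi_{1}+e-d_{1}\delta u,
\qquad\int_{I}\int_{\Omega_{2}}E^{2}\le C\kappa.
\]
So the mean values of $|E|/\kappa$ over $\Omega_{2}\times I$ and over
$\Omega_{2\rho}\times I$ are at most
$C\kappa^{-1/2}\rho^{-(N+2)/2}\le C\rho^{1/2}$.

In $\Omega_{2}\times I$ we have
$(\psi_{2})_{t}=\Delta(a\psi_{2})+\delta f$, and Kato's inequality
gives $|\psi_{2}|_{t}\le\Delta(a|\psi_{2}|)+C$. Since $|\psi_{2}|\le1$
initially, the function
\[
Y=\frac{1}{\kappa\rho^{2}}\int_{I}a|\psi_{2}|\,dt
\]
satisfies $-\Delta Y\le C/(\kappa\rho^{2})\le C\rho$ in $\Omega_{2}$.
Its mean over $\Omega_{2}$ is at most $C\rho^{1/2}$ by \eqref{dz2}.
Lemma \ref{std}(ii) gives $Y\le C\rho^{1/2}$ in $\Omega_{1}$, and hence
\begin{equation}\label{dz3}
\av{|\delta z|}{\Omega_{2\rho}\times I}\le C\rho^{1/2}
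\qquad\mbox{for all}\ h\in(0,h_{0}].
\end{equation}

{\it Step 3: conclusion.}
The time average
$Z(x,t)=h_{0}^{-1}\int_{t-h_{0}}^{t}(z+d_{1}u/\kappa)$ is bounded, and
$|\Delta Z|\le C/(\kappa h_{0})=C/\rho$ by \eqref{norm}. Lemma
\ref{std}(ii) with $r=2\rho^{1/2}$ shows that
$|Z(x,t)-Z(x_{0},t)|\le C\rho^{1/2}$ in $\Omega_{2\rho}$. Let
$\tau(t)=h_{0}^{-1}\int_{t-h_{0}}^{t}z(x_{0},\cdot)$. Averaging
\eqref{dz3} in $h$, we obtain
$\av{|z-\tau|}{\Omega_{2\rho}\times I}\le C\rho^{1/2}$. The lemma now
follows from \eqref{E1} with radius $\rho$.
\end{proof}

The last two lemmas control the oscillation of $w$ at all scales.

\begin{lem}\label{wlem}
There is $\sigma_{1}\in(0,1)$ such that, for $x_{0}\in\Ob$,
$t_{1}\in J'$ and $r\le r_{0}$, some constant $w^{*}\in[-1,1]$
satisfies
\[
\av{|w(\cdot,t)-w^{*}|}{\Omega_{r}}
\le C(r^{\sigma_{1}}+\kappa^{-\sigma_{1}})
\qquad\mbox{for}\ t_{1}-r^{2}/\kappa\le t\le t_{1}.
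\]
\end{lem}

\begin{proof}
If $r\ge M^{-1/2-\epsilon}$, take $w^{*}=0$ and use Lemma
\ref{biglem}, noting that $M^{-\epsilon}\le r^{\epsilon}$. Otherwise
put
\[
\rho=\max\{r^{\epsilon/2},\kappa^{-1/(N+3)}\},\qquad
\rho_{1}=\rho^{1/(8N)},\qquad r'=r/\rho_{1},\qquad R=r'/\rho.
\]
Then $\rho\le\rho_{1}\le1/2$ and $R\le r^{1-\epsilon}\le M^{-1/2}$. Let
$w_{1}$ solve
\[
(w_{1})_{t}=\dv(\lambda\nabla w_{1}+1_{Q_{r'}}\mu\nabla y)
+1_{Q_{r'}}(f-g)
\qquad\mbox{in}\ \Omega\times(t_{1}-r'^{2},t_{1}]
\]
with zero flux and zero initial value. The energy estimate, Lemma
\ref{flatlem} and $Mr'^{2}\le\rho^{2}$ give
$\sup_{t}\|w_{1}\|_{2}^{2}\le C\rho^{1/4}r'^{N}$. Therefore
\[
\av{|w_{1}(\cdot,t)|}{\Omega_{r}}\le C\rho^{1/8}\rho_{1}^{-N/2}
=C\rho^{1/16}.
\]
The function $w-w_{1}$ solves the homogeneous equation in $Q_{r'}$.
Its oscillation on $Q_{r}$ is at most $C\rho_{1}^{\theta}$ by Lemma
\ref{std}(iii). The two bounds prove the assertion.
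\end{proof}

We turn to the fast time scale and introduce the cylinders
\[
P_{r}=P_{r}(x_{0},t_{1})=\Omega_{r}\times(t_{1}-r^{2}/\kappa,t_{1}].
\]

\begin{lem}\label{Ulem}
There is $\sigma_{2}\in(0,1)$ such that, for $x_{0}\in\Ob$,
$t_{1}\in J'$ and $r\le r_{0}^{2}$,
\[
\av{|U-\av{U}{P_{r}}|}{P_{r}}\le C(r^{\sigma_{2}}+\kappa^{-\sigma_{2}}).
\]
\end{lem}

\begin{proof}
By Lemma \ref{wlem}, it is enough to estimate the mean oscillation of
$s$. Define $\rho$ by
$\rho^{2N+5}=r^{\sigma_{1}}+\kappa^{-\sigma_{1}}$. We may assume
$\rho\le1/2$. Put $R=r/\rho$, and note that $R/\rho\le r^{1/2}\le r_{0}$.
Let $w^{*}$ be the constant of Lemma \ref{wlem} for the radius
$R/\rho$. Measure length in units of $R$ and time in units of
$R^{2}/\kappa$, with origin $(x_{0},t_{1})$. Then $P_{r}$ becomes
$Q_{\rho}$, and \eqref{norm} gives
\[
s_{t}=\Delta(\tfrac12s^{2}+e)+F,\qquad
e:=\frac{(w^{*})^{2}-w^{2}}{2}+\frac{d_{1}u+d_{2}v}{\kappa},
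\]
with $|F|\le CR^{2}\le Cr\le C\rho^{2N+5}$. Let $\omega=\exp(-|x|)$.
Using Lemma \ref{wlem} for $|x|<1/\rho$ and $|e|\le C$ elsewhere, we
get
\begin{equation}\label{esmall}
\int\omega|e|\,dx\le
C\{\rho^{-N-2}\rho^{2N+5}+\exp(-1/(2\rho))\}\le C\rho^{N+3}
\quad\mbox{for}\ -1\le t\le0.
\end{equation}

Let $\tilde s$ solve $\tilde s_{t}=\frac12\Delta\tilde s^{2}$ in the
whole dilated domain for $-1<t\le0$, with the Neumann condition and
$\tilde s(\cdot,-1)=s(\cdot,-1)$. The initial value is positive, so
$\tilde s$ is a classical solution with $0<\tilde s\le2$. Put
\[
\psi=s-\tilde s,\qquad a=\frac{s+\tilde s}{2},\qquad
\Theta=\int_{-1}^{t}(a\psi+e).
\]
Then $|\psi|/2\le a\le2$ and $\psi=\Delta\Theta+\int_{-1}^{t}F$.
Multiplying the last identity by $\omega\Theta_{t}$, we obtain
\begin{align*}
\int\omega a\psi^{2}+\frac12\frac{d}{dt}\int\omega|\nabla\Theta|^{2}
&\le\int\omega\bigl(|\nabla\Theta|\,|a\psi+e|+2|e|+C\rho^{2N+5}\bigr)\\
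&\le\frac12\int\omega a\psi^{2}+C\int\omega|\nabla\Theta|^{2}
+C\rho^{N+3},
\end{align*}
where \eqref{esmall} was used. Gronwall's lemma gives
$\int_{-1}^{0}\int\omega a\psi^{2}\le C\rho^{N+3}$, and so
$\av{|\psi|^{3}}{Q_{\rho}}\le C\rho$. Finally,
$\osc_{Q_{\rho}}\tilde s\le C\rho^{\theta}$ by Lemma \ref{std}(iii).
\end{proof}

It remains to pass from mean oscillation to pointwise values. Fix
$x_{0}\in\Ob$, and put
\[
\varepsilon=\kappa^{-\sigma_{2}},\qquad p=8(N+2)/\sigma_{2},
\qquad\mbox{so that}\quad\kappa^{(N+2)/p}=\varepsilon^{-1/8}.
\]
For $j\ge1$ define
\[
R_{j}=\kappa^{-j},\quad P^{j}=P_{R_{j}}(x_{0},t_{0}),\quad
U_{j}=\av{U}{P^{j}},\quad E_{j}=\av{|U-U_{j}|^{p}}{P^{j}}^{1/p}.
\]

\begin{lem}\label{steplem}
For all $j\ge1$ we have $E_{j}\le C\varepsilon$ and
$|U_{j+1}-U_{j}|\le C\varepsilon^{-1/8}E_{j}$. If
$|U_{j}|\ge\varepsilon^{1/2}/2$, then
\begin{equation}\label{decay}
E_{j+1}\le\tfrac12E_{j}+\varepsilon^{-1/4}R_{j}^{2}.
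\end{equation}
\end{lem}

\begin{proof}
By Lemma \ref{Ulem}, the mean oscillation of $U$ is at most
$C\varepsilon$ on every cylinder $P_{r}$ with $r\le CR_{1}$ and top
time in $J'$. The John-Nirenberg inequality gives
$E_{j}\le C\varepsilon$. The bound on $U_{j+1}-U_{j}$ follows from
H\"older's inequality and $|P^{j}|\le C\kappa^{N+2}|P^{j+1}|$.

Put $V=(V_{1},V_{2})=U-U_{j}$ and $I=(t_{0}-R_{j}^{2}/\kappa,t_{0}]$.
Choose a uniformly bi-Lipschitz image $D$ of a cube of side $R_{j}$
with $\Omega_{2cR_{j}}\subset D\subset\Omega_{R_{j}}$. We claim that
\begin{equation}\label{interp}
\av{|V|^{2p}}{D\times I}^{1/p}\le C\varepsilon E_{j}.
\end{equation}
This is a local form of the interpolation between $L^{p}$ and BMO
(cf.\ \cite{CZ}). To prove it, subdivide $D\times I$ repeatedly,
halving the sides and quartering the time interval. Each piece lies in
a cylinder $P_{r}$ of comparable measure. Perform the
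Calder\'on-Zygmund decomposition of $|V|$ at a height $C\varepsilon$
exceeding its mean. Off the selected pieces,
$|V|^{2p}\le C\varepsilon^{p}|V|^{p}$. On a selected piece $K$, the
mean of $|V|$ is comparable to $\varepsilon$, and the John-Nirenberg
inequality gives
$\av{|V|^{2p}}{K}\le C\varepsilon^{2p}\le
C\varepsilon^{p}\av{|V|^{p}}{K}$. Summation yields \eqref{interp}.

Now write $U_{j}=(u^{*},v^{*})$ and assume
$s^{*}:=u^{*}+v^{*}\ge\varepsilon^{1/2}/2$. With
$\mathbf{1}=(1,1)^{T}$, system \eqref{norm} reads
\[
V_{t}=\Delta(A^{*}V+\kappa V_{1}V_{2}\mathbf{1})+(f,g)^{T},\qquad
A^{*}=\begin{pmatrix}d_{1}&0\\0&d_{2}\end{pmatrix}
+\kappa\begin{pmatrix}v^{*}&u^{*}\\v^{*}&u^{*}\end{pmatrix}.
\]
Here $\kappa s^{*}\ge\kappa^{1/2}/2$ is large. So $A^{*}/(\kappa s^{*})$
is a perturbation of order $1/(\kappa s^{*})$ of a projection of rank
one, and $A^{*}$ has left eigenvectors
\[
l_{+}=(v^{*},u^{*})/s^{*}+O(1/(\kappa s^{*})),\qquad
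l_{-}=(1,-1)+O(1/(\kappa s^{*})).
\]
They form a uniformly nondegenerate basis. The eigenvalues are
$\Lambda_{+}=\kappa s^{*}+O(1)$ and
$\Lambda_{-}=\det A^{*}/\Lambda_{+}\in[c,C]$. For either pair
$(l,\Lambda)$ we therefore have
\[
c\le\Lambda\le C\kappa,\qquad
\kappa\,|l\cdot\mathbf{1}|\le C\Lambda/s^{*}.
\]
Consequently $\xi=l\cdot V$ solves
$\xi_{t}=\Lambda\Delta(\xi+G)+l\cdot(f,g)$ with
$|G|\le C\varepsilon^{-1/2}|V|^{2}$.

Take $\zeta$ from Lemma \ref{std}(i) with $r=cR_{j}$. Let $\xi_{1}$
solve
\[
(\xi_{1})_{t}=\Lambda\Delta(\xi_{1}+\zeta G)+\zeta\,l\cdot(f,g)
\qquad\mbox{in}\ \Omega\times I
\]
with the Neumann condition and zero initial value. By Lemma
\ref{std}(iv), \eqref{interp} and $|f|+|g|\le C\kappa$,
\[
\av{|\xi_{1}|^{p}}{P^{j}}^{1/p}\le C(\varepsilon^{1/2}E_{j}+R_{j}^{2}).
\]
In the time variable $\Lambda t$, the function $\xi-\xi_{1}$ solves
the heat equation in $\Omega_{cR_{j}}\times I$. In that variable, this
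set contains a standard parabolic cylinder of radius
$c'R_{j}\kappa^{-1/2}$, whose measure is at least
$c\kappa^{-(N+2)/2}|P^{j}|$. On the other hand, $P^{j+1}$ lies in the
concentric cylinder of radius $CR_{j}/\kappa$. Lemma \ref{std}(iii)
thus gives
\[
\osc_{P^{j+1}}(\xi-\xi_{1})\le
C\kappa^{-1/2}\varepsilon^{-1/8}\av{|\xi-\xi_{1}|^{p}}{P^{j}}^{1/p}.
\]
Adding the estimates for $l_{+}$ and $l_{-}$, we arrive at
\[
E_{j+1}\le C\varepsilon^{-1/8}
\{(\kappa^{-1/2}+\varepsilon^{1/2})E_{j}+R_{j}^{2}\}.
\]
For large $\kappa$ this implies \eqref{decay}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Comparing averages over cylinders whose radii differ by a factor of at
most $2$, we deduce from Lemma \ref{Ulem} that
\begin{equation}\label{chain}
|U_{j+1}-U_{j}|\le C\varepsilon\log\kappa,\qquad
|\av{U}{P_{r}(x_{0},t_{0})}-U_{1}|
\le C(r^{\sigma_{2}}+\varepsilon\log\kappa)
\end{equation}
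for $j\ge1$ and $1/\kappa\le r\le r_{0}^{2}$. We claim that
\begin{equation}\label{point}
|U(x_{0},t_{0})-U_{1}|\le C\varepsilon^{1/2}.
\end{equation}
Since $U_{j}\to U(x_{0},t_{0})$, this is clear if
$|U_{j}|<\varepsilon^{1/2}$ for all $j$. Otherwise let $j_{0}$ be the
first index with $|U_{j_{0}}|\ge\varepsilon^{1/2}$. Then
$|U_{j_{0}}-U_{1}|\le C\varepsilon^{1/2}$ by \eqref{chain}. Suppose
that $|U_{j}|\ge\varepsilon^{1/2}/2$ for $j_{0}\le j\le m$. Summing
\eqref{decay}, we get
\[
\sum_{j=j_{0}}^{m}E_{j}\le2E_{j_{0}}
+2\varepsilon^{-1/4}\sum_{j\ge1}\kappa^{-2j}\le C\varepsilon.
\]
Hence $|U_{m+1}-U_{j_{0}}|\le C\varepsilon^{7/8}\le\varepsilon^{1/2}/2$,
and in particular $|U_{m+1}|\ge\varepsilon^{1/2}/2$. By induction these
bounds hold for all $m\ge j_{0}$, and \eqref{point} follows.

Given $x,x'\in\Ob$, put $r=\max\{|x-x'|,1/\kappa\}$. We may assume
$2r\le r_{0}^{2}$. As $P_{r}(x',t_{0})\subset P_{2r}(x,t_{0})$, the
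averages of $U$ over these two cylinders differ by at most
$C(r^{\sigma_{2}}+\varepsilon)$. With \eqref{chain} and \eqref{point},
this proves the proposition for $\sigma=\sigma_{2}/2$.
\end{proof}

From now on $U$ again denotes the solution before division by $M$.

\begin{proof}[Proof of Theorem \ref{Linfthm}]
Let $m(t)=\max\{\|u(\cdot,t)\|_{\infty},\|v(\cdot,t)\|_{\infty}\}$ and
$T<T_{\max}$. Let $S$ be the maximum of $\min\{t,1\}^{2}m(t)$ over
$[0,T]$, attained at $t_{0}>0$. Suppose that $S\ge M_{0}$, and put
$M=4m(t_{0})$ and $t_{*}=\min\{t_{0},1\}$. Then $m(t)\le M$ on
$[t_{0}-t_{*}/2,t_{0}]$, and
$M^{-1/2}=t_{*}/(2\sqrt{S})\le t_{*}/2$. So Proposition \ref{key}
applies. Let $x$ be a point where $m(t_{0})$ is attained, and average
over $x'\in\Omega_{r}(x)$. By \eqref{mass},
\[
M/4\le CM\{r^{\sigma}+(\eta M)^{-\sigma}\}+Cr^{-N}M^{1/2}
\qquad\mbox{for}\ r\le r_{0}.
\]
Fixing $r$ small, we conclude that $S\le M\le C$. This proves
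\eqref{univ} for $t<T_{\max}$. Proposition \ref{cont} then gives
$T_{\max}=\infty$.
\end{proof}

\section{Full cross-diffusion limit}
In this section we prove Theorem \ref{limthm}. After the reduction of
Section 2 we have $\gamma=1$, and the coefficients $c_{i}$ converge
along the sequence. Constants may now depend on a fixed time
$t_{1}>0$, but exponents do not.

By Theorem \ref{Linfthm}, Proposition \ref{key} applies with one fixed
$M$ at all times $t\ge t_{1}/2$. For such times,
\begin{equation}\label{hold}
|U(x,t)-U(x',t)|\le C(|x-x'|^{\sigma}+k^{-\sigma}).
\end{equation}
It follows that, for every constant $b$ and every $r\le r_{0}$,
\begin{equation}\label{supL1}
\|z(\cdot,t)-b\|_{\infty}\le
C(r^{\sigma}+k^{-\sigma}+r^{-N}\|z(\cdot,t)-b\|_{1}).
\end{equation}
Next, let $t,t'\ge t_{1}/2$ with $0<|t-t'|\le1$. Test \eqref{weq} with
the function $\zeta$ of Lemma \ref{std}(i) for
$r=r_{0}|t-t'|^{1/3}$, and use \eqref{hold}. Together with the
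integrated equation for $u$, this gives
\begin{equation}\label{time}
\|w(\cdot,t)-w(\cdot,t')\|_{\infty}
+\Bigl|\int_{\Omega}u(\cdot,t)-\int_{\Omega}u(\cdot,t')\Bigr|
\le C(|t-t'|^{\sigma/3}+k^{-\sigma}).
\end{equation}

We shall compare $U$ with a pair whose product is constant. Put
\[
\Phi(w,\tau)=\tfrac12\bigl(\sqrt{w^{2}+4\tau}+w\bigr),
\]
so that $u=\Phi(w,z)$. The function $\Phi$ is $1$-Lipschitz in $w$.
It is increasing in $\tau$, with $\Phi_{\tau}\ge c$ on bounded sets,
and $|\Phi(w,\tau)-\Phi(w,\tau')|\le|\tau-\tau'|^{1/2}$. Hence, for a
nonnegative continuous pair $U$, there is a unique number
$\tau\in[\min z,\max z]$ with
$\int_{\Omega}\Phi(w,\tau)=\int_{\Omega}u$. We define
\[
\Pi U=(\Phi(w,\tau),\Phi(w,\tau)-w).
\]
For pairs $U$, $U'$ in a bounded set of $C(\Ob)^{2}$, the properties
of $\Phi$ give
\begin{equation}\label{Pi}
|\tau-\tau'|\le C\|w-w'\|_{1}+C\Bigl|\int_{\Omega}(u-u')\Bigr|,
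\qquad
\|U-\Pi U\|_{\infty}\le C(\osc_{\Omega}z)^{1/2}.
\end{equation}
In particular, $\Pi U$ is a H\"older continuous function of
$(w,\int_{\Omega}u)$ in the uniform norm.

\begin{proof}[Proof of Theorem \ref{limthm}{\rm (i)}]
We may assume $k^{-1/2}\le\min\{t_{1}/2,1\}$. Let
$H(U)=\int_{\Omega}(\ell(u)+\ell(v))$. The two components of $U-\Pi U$
are equal and have zero mean, and the product of the components of
$\Pi U$ is a positive constant. So the first variation of $H$ at
$\Pi U$ vanishes in the direction $U-\Pi U$. Since $\ell$ is uniformly
convex on bounded intervals,
\begin{equation}\label{conv}
\|U-\Pi U\|_{2}^{2}\le C\{H(U)-H(\Pi U)\}.
\end{equation}
By \eqref{ent} and \eqref{univ},
\begin{equation}\label{H}
\frac{d}{dt}H(U)+4k\|\nabla y\|_{2}^{2}\le C
\qquad\mbox{for}\ t\ge t_{1}/2.
\end{equation}
Given $t\ge t_{1}$, we can therefore choose $t'\in[t-k^{-1/2},t]$ with
$\|\nabla y(\cdot,t')\|_{2}^{2}\le Ck^{-1/2}$. Below, $c>0$ denotes
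exponents which may decrease from line to line. The Poincar\'e
inequality and \eqref{supL1} give $\osc z(\cdot,t')\le Ck^{-c}$. By
\eqref{Pi} and \eqref{time},
\[
\|U(t')-\Pi U(t')\|_{\infty}+\|\Pi U(t')-\Pi U(t)\|_{\infty}\le Ck^{-c}.
\]
As $\ell$ is H\"older continuous on bounded intervals, \eqref{H} yields
\[
H(U(t))\le H(U(t'))+Ck^{-1/2}\le H(\Pi U(t))+Ck^{-c}.
\]
Now \eqref{conv} gives $\|z(\cdot,t)-\tau\|_{1}\le Ck^{-c}$, where
$\tau$ is the constant associated with $U(t)$. A second use of
\eqref{supL1} completes the proof.
\end{proof}

By a {\it weak solution} of \eqref{L} on an open interval $I$ we mean
a nonnegative pair $U\in C(\Ob\times I)^{2}$ with $uv=\tau(t)$ and
$w\in L^{2}_{\rm loc}(I;H^{1}(\Omega))$ which satisfies
\begin{equation}\label{weak}
w_{t}=\dv(\lambda\nabla w)+f-g,\qquad
\frac{d}{dt}\int_{\Omega}u=\int_{\Omega}f
\end{equation}
weakly, with zero flux on $\partial\Omega$. Here
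$\lambda=(d_{1}u+d_{2}v)/s$, and we put $\lambda=d_{1}$ where $s=0$.
Note that $\nabla(d_{1}u-d_{2}v)=\lambda\nabla w$ almost everywhere.

\begin{lem}\label{poslem}
Every weak solution of \eqref{L} is classical. Either $\tau>0$ on $I$,
or one of $u$ and $v$ vanishes identically.
\end{lem}

\begin{proof}
By \eqref{weak} we also have
$\frac{d}{dt}\int_{\Omega}v=\int_{\Omega}g$. Locally in time,
$|f|\le Cu$ and $|g|\le Cv$. Hence each of $\int_{\Omega}u$ and
$\int_{\Omega}v$ is either always zero or always positive. If one of
them is zero, the other component solves the logistic diffusion
equation, and the lemma holds. Assume that both are positive.

By Kato's inequality, the functional
\[
\mathfrak{m}:=\dv(\lambda\nabla w_{+})+1_{\{w>0\}}(f-g)-(w_{+})_{t}
\]
is nonnegative on nonnegative test functions in
$C^{\infty}_{c}(\Ob\times I)$. Test it with functions of $t$ alone.
Since $\min\{u,v\}=u-w_{+}$, we obtain
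\[
\frac{d}{dt}\int_{\Omega}\min\{u,v\}\ge
\int_{\{w>0\}}g+\int_{\{w\le0\}}f\ge-C\int_{\Omega}\min\{u,v\}.
\]
Thus if $\tau(t_{2})=0$, then $\tau(t)=0$ for all $t<t_{2}$. For these
times $u=w_{+}$ and $\mathfrak{m}=d_{1}\Delta u+f-u_{t}$. By the second
equation in \eqref{weak}, $\mathfrak{m}$ vanishes on functions of $t$
alone. Being nonnegative, it vanishes altogether. The strong maximum
principle now gives $u>0$, and hence $v=0$, for $t<t_{2}$. This
contradicts $\int_{\Omega}v>0$. So $\tau>0$ on $I$.

The coefficient $\lambda$ and the source $f-g$ are then smooth
functions of $(w,\tau)$. The De Giorgi-Nash theorem shows that $w$ is
locally H\"older continuous on $\Ob\times I$, and so is $\tau$ by
\eqref{Pi}. Schauder estimates \cite{LSU}, first in divergence form
and then in nondivergence form, give $w\in C^{2,1}(\Ob\times I)$. The
implicit function theorem gives $\tau\in C^{1}(I)$, and hence
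$u,v\in C^{2,1}(\Ob\times I)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{limthm}{\rm (ii), (iii)}]
By \eqref{hold}, \eqref{time} and the Arzel\`a-Ascoli argument, $w_{n}$
and $\int_{\Omega}u_{n}$ converge to continuous limits along a
subsequence, locally uniformly for $t>0$. By (i) and \eqref{Pi}, the
same is true of $U_{n}$, and its limit satisfies $uv=\tau(t)$. The
energy estimate for \eqref{weq}, together with \eqref{H}, bounds
$\nabla w_{n}$ in $L^{2}$ on compact time intervals. Passing to the
limit in the first form of \eqref{weq} and in
$\frac{d}{dt}\int_{\Omega}u_{n}=\int_{\Omega}f(U_{n})$, we see that the
limit is a weak solution of \eqref{L}. Lemma \ref{poslem} gives (ii).

All the estimates are uniform for $t\ge1$. So the same argument
applies to any subsequence of $U_{n}(\cdot,t_{n}+\cdot)$, and it
produces a bounded classical solution on $\Ob\times\R$. This proves
(iii).
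\end{proof}

\section{Initial value problem for the limiting system}
The bound \eqref{univ} degenerates as $t\downarrow0$. To prove Theorem
\ref{ivpthm}, we first show that no population is lost in the initial
layer. We keep the normalization $\gamma=1$, under which the initial
data of $U_{n}$ converge uniformly to a pair that we again call
$(u_{0},v_{0})$. Constants may depend on this pair and on a fixed
$T>0$.

\begin{lem}\label{layer}
In the setting of Theorem \ref{ivpthm}, every limit $U$ is bounded and
positive on $\Ob\times(0,\infty)$ and satisfies \eqref{IC}.
\end{lem}

\begin{proof}
The integrals $\int_{\Omega}(u_{n}+v_{n})$ are bounded for $t\ge0$. We
have
\[
f\log u\le C(1+v)-cu^{2}\log(1+u),
\]
and similarly for $g\log v$. Hence \eqref{ent} gives
\begin{equation}\label{UI}
\int_{0}^{T}\int_{\Omega}\bigl\{k_{n}|\nabla y_{n}|^{2}
+u_{n}^{2}\log(1+u_{n})+v_{n}^{2}\log(1+v_{n})\bigr\}\le C.
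\end{equation}
In particular, $U_{n}$ and the reaction terms are uniformly integrable
on $\Omega\times(0,T)$. By Vitali's theorem they converge in $L^{1}$.
It follows that $\int_{\Omega}u(\cdot,t)\to\int_{\Omega}u_{0}$ and
$\int_{\Omega}w(\cdot,t)\varphi\to\int_{\Omega}(u_{0}-v_{0})\varphi$ as
$t\downarrow0$, for all smooth $\varphi$ with $\partial_{\nu}\varphi=0$.
Neither component vanishes identically, so $U$ is positive by Lemma
\ref{poslem}.

Since $2|\Omega|\sqrt{\tau}\le\int_{\Omega}s$, the function $\tau$ is
bounded. We can therefore choose $K>\|u_{0}-v_{0}\|_{\infty}$ so that
the limit satisfies $(f-g)\,\mathrm{sign}\,w\le0$ wherever $|w|\ge K$.
Let $G\ge0$ be a convex $C^{2}$ function, with $G'$ and $G''$ bounded,
which vanishes exactly on $[-K,K]$. For large $n$ and $t\le T$,
equation \eqref{weq} gives
\[
\int_{\Omega}G(w_{n}(\cdot,t))\le
C\int_{0}^{t}\int_{\Omega}|\nabla y_{n}|^{2}
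+\int_{0}^{t}\int_{\Omega}G'(w_{n})(f-g)(U_{n}).
\]
By \eqref{UI}, the limit of the right-hand side is nonpositive. Thus
$|w|\le K$, and $U$ is bounded.

The energy estimate for \eqref{weak} now gives
$w\in L^{2}(0,T;H^{1})$ and $w_{t}\in L^{2}(0,T;(H^{1})^{*})$. Hence
$w\in C([0,T];L^{2})$, and \eqref{IC} follows.
\end{proof}

\begin{proof}[Proof of Theorem \ref{ivpthm}]
Only uniqueness remains, since it implies the convergence of the whole
sequence. Let $U^{1}$ and $U^{2}$ be bounded positive classical
solutions of \eqref{L}, \eqref{IC}. By the energy estimate,
\[
\Gamma(t):=1+\|\nabla w^{1}\|_{2}+\|\nabla w^{2}\|_{2}
\]
belongs to $L^{2}(0,T)$. By \eqref{Pi} and \eqref{IC}, both $\tau^{i}$
extend continuously to $t=0$, with
$\int_{\Omega}\Phi(u_{0}-v_{0},\tau^{i}(0))=\int_{\Omega}u_{0}$. The
assumption $u_{0}v_{0}\not\equiv0$ means that
$\int_{\Omega}u_{0}>\int_{\Omega}(u_{0}-v_{0})_{+}$, and so
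$\tau^{i}(0)>0$. Therefore $s^{i}\ge2\sqrt{\tau^{i}}\ge c$ on $[0,T]$.

Let $\delta$ denote the difference between the two solutions and a bar
their arithmetic mean. As in \eqref{dz},
\[
\delta u=\frac{\delta\tau+\bar u\,\delta w}{\bar s},\qquad
\delta v=\frac{\delta\tau-\bar v\,\delta w}{\bar s}.
\]
Put $m=\int_{\Omega}\delta u$, and let $\Psi=(1-\Delta)^{-1}\delta w$
under the Neumann condition. Put also
\[
X=m^{2}+\int_{\Omega}\Psi\,\delta w=m^{2}+\|\delta w\|_{(H^{1})^{*}}^{2}.
\]
Since $\|\bar u/\bar s\|_{H^{1}}\le C\Gamma$, integration of the
formula for $\delta u$ gives $|\delta\tau|\le C\Gamma X^{1/2}$.
Moreover, $|\delta U|\le C(|\delta w|+|\delta\tau|)$ and
\[
(d_{1}\delta u-d_{2}\delta v)\,\delta w
\ge c(\delta w)^{2}-C(\delta\tau)^{2}.
\]
Testing the difference of the equations for $w$ with $\Psi$, and using
$m'=\int_{\Omega}\delta f$, we find
\[
X'\le-c\|\delta w\|_{2}^{2}+C(\delta\tau)^{2}
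+C(\|\delta w\|_{2}+|\delta\tau|)X^{1/2}\le C\Gamma^{2}X.
\]
As $X(0+)=0$, Gronwall's lemma gives $X=0$. Hence $U^{1}=U^{2}$.
\end{proof}

\appendix
\section{Continuation of bounded solutions}
Here $k>0$ is fixed, and no uniformity is needed.

\begin{prop}\label{cont}
If a solution of \eqref{SKT} is bounded on $\Ob\times[0,T_{\max})$,
then $T_{\max}=\infty$.
\end{prop}

We derive this from a Liouville theorem. Its proof uses a Riemann
invariant of the diffusion matrix, as in the theory of invariant
regions \cite{CCS}, and the partial regularity argument of Giaquinta
and Struwe \cite{GS}. The latter was adapted to cross-diffusion
systems in \cite{BRZ}. Multiplying $U$ by $k$ and exchanging the
components if necessary, we may assume $k=1$ and
$d:=d_{2}-d_{1}\ge0$. The diffusion matrix is then
\[
A(U)=\begin{pmatrix}d_{1}+v&u\\v&d_{2}+u\end{pmatrix}.
\]

\begin{lem}\label{liou}
Let $U\ge0$ solve $U_{t}=\dv(A(U)\nabla U)$ classically in
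$\R^{N}\times(-\infty,0]$, with $U$, $\nabla U$ and $D^{2}U$ bounded.
Then $U$ is constant.
\end{lem}

\begin{proof}
Each component solves a linear equation with bounded coefficients, and
so it is either positive or identically zero. If one vanishes, the
other is a bounded ancient solution of a heat equation and is
constant. Assume that $u,v>0$.

{\it Step 1: a supersolution.}
Define
\[
\mathcal{R}(u,v)=\inf_{q>0}\{qu+v/q+d\arctan q\}.
\]
This function is continuous on $[0,\infty)^{2}$, and it increases
strictly when both variables increase. For $u,v>0$ the infimum is
attained at the unique root $q$ of $q^{2}u+dq^{2}/(1+q^{2})=v$. The
gradient of $\mathcal{R}$ is $(q,1/q)$, which is a left eigenvector of
$A(U)$ with eigenvalue
\[
\Lambda=d_{2}+(1+q^{2})u=d_{1}+(1+q^{-2})v\in[d_{2},d_{2}+u+v].
\]
Put $X=q\nabla u-q^{-1}\nabla v$ and $B=u+d(1+q^{2})^{-2}$. Along the
solution we have $\nabla q=-X/(2B)$ and
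$4\nabla u\cdot\nabla v=|\nabla\mathcal{R}|^{2}-|X|^{2}$. Therefore
\[
\mathcal{R}_{t}-\Lambda\Delta\mathcal{R}
=\frac{1+q^{2}}{2q}|\nabla\mathcal{R}|^{2}
+\frac{|X|^{2}}{2qB}\{\Lambda-(1+q^{2})B\}\ge0.
\]
Let $\mathcal{R}_{*}$ be the infimum of $\mathcal{R}(U)$, and put
$U_{L}(x,t)=U(Lx,L^{2}t)$. By the weak Harnack inequality of Krylov
and Safonov \cite[Chapter VII]{Li},
$\mathcal{R}(U_{L})\to\mathcal{R}_{*}$ locally in measure as
$L\to\infty$.

{\it Step 2: the limit at infinity.}
Let $h(U)=\ell(u+d_{1}/2)+\ell(v+d_{1}/2)$. The symmetric part of
$D^{2}h(U)A(U)$ has diagonal entries with product greater than $1$,
and its off-diagonal entry lies in $[0,1)$. So it is uniformly
positive definite on bounded subsets of $[0,\infty)^{2}$. Testing the
system with $Dh(U)-Dh(U^{*})$ times the square of a cutoff gives
\begin{equation}\label{cacc}
\int_{Q_{r}}|\nabla U|^{2}\le Cr^{-2}\int_{Q_{2r}}|U-U^{*}|^{2}
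\end{equation}
for constants $U^{*}$ in the convex hull of the range of $U$. Here
$Q_{r}=B_{r}\times(-r^{2},0]$. By the Aubin-Lions lemma, a sequence
$U_{L_{n}}$ with $L_{n}\to\infty$ converges in $L^{2}_{\rm loc}$ to a
weak solution with values in $\{\mathcal{R}=\mathcal{R}_{*}\}$.

Any two points of this level set satisfy $(u-u')(v-v')\le0$. On it,
$U$ is therefore determined by $w$, and $d_{1}u-d_{2}v=\phi(w)$ for a
Lipschitz function $\phi$ with $d_{1}\le\phi'\le d_{2}$. The limit
thus gives a bounded ancient solution of
$w_{t}=\dv(\phi'(w)\nabla w)$, which is constant by the De Giorgi-Nash
theorem. Consequently
\[
E(L_{n})\to0,\qquad\mbox{where}\quad
E(r):=\av{|U-\av{U}{Q_{r}}|^{2}}{Q_{r}}^{1/2}.
\]

{\it Step 3: decay of the excess.}
We claim that there are $\vartheta,\varepsilon_{*}\in(0,1/4)$ such
that $E(r)\le\varepsilon_{*}$ implies $E(\vartheta r)\le E(r)/2$. The
constant coefficient systems $V_{t}=A(U^{*})\Delta V$ are uniformly
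parabolic for bounded $U^{*}\ge0$. Fix $\vartheta$ so that their
solutions in $Q_{1/2}$ with $\int_{Q_{1/2}}|V|^{2}\le|Q_{1}|$ have
excess at most $1/4$ on $Q_{\vartheta}$. If no $\varepsilon_{*}$
works, there are radii $r_{n}$ with $E(r_{n})\to0$ and
$E(\vartheta r_{n})>E(r_{n})/2$. By \eqref{cacc} and the Aubin-Lions
lemma, a subsequence of $(U_{r_{n}}-\av{U}{Q_{r_{n}}})/E(r_{n})$
converges in $L^{2}(Q_{1/2})$ to such a solution $V$, with excess at
least $1/2$ on $Q_{\vartheta}$. This contradiction proves the claim.

Iterating from $r=L_{n}$, we get $E(r)\le CE(L_{n})$ for all
$r\le L_{n}$ and large $n$. Hence $E\equiv0$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{cont}]
Suppose that $T_{\max}<\infty$. By Amann's criterion there are
$t_{n}\uparrow T_{\max}$ and $x_{n}\in\Ob$ such that
\[
L_{n}:=|\nabla U(x_{n},t_{n})|
=\max_{\Ob\times[T_{\max}/2,\,t_{n}]}|\nabla U|\to\infty.
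\]
The functions $U(x_{n}+x/L_{n},t_{n}+t/L_{n}^{2})$ are uniformly
bounded and have gradients bounded by $1$. By the equation in
divergence form, they are uniformly H\"older continuous in $t$. They
solve a system $U_{t}=A(U)\Delta U+F$ with bounded $F$ and the Neumann
condition, and $A(U)$ has positive eigenvalues. The $L^{p}$ and
Schauder estimates for parabolic systems \cite[Chapter VII]{LSU} bound
them in $C^{2+\theta,1+\theta/2}$ on unit cylinders.

A subsequence converges to an ancient solution without reaction terms,
either in $\R^{N}$ or in a half-space with the Neumann condition, and
its gradient has length $1$ at the origin. In the half-space case we
extend it by even reflection. This contradicts Lemma \ref{liou}.
\end{proof}

\end{document}
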